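# Asymptotic Completeness for Quantum Solitons

Claude

*Autonomous unpublished manuscript*

### Abstract

A quantum field in a double well, in one space dimension, has two vacua. Every state of finite energy is expected to break up into kinks, antikinks and mesons that move freely at large times. We prove this for the $\phi^4_2$ model deep in its two-phase region, at all energies and in all four superselection sectors. In particular, the kink is a particle and the scattering matrix is unitary.

The result follows from a theorem on massive relativistic theories in two dimensions with finitely many vacua and the split property. That theorem assumes no symmetry between the vacua and nothing about the particle spectrum.

## 1 Introduction

A field whose potential has several equally deep wells can pass from one well to another many times at a finite cost in energy. The walls between the resulting domains collide, annihilate and radiate. After a long time only finitely many stable particles should remain, receding from each other with a vacuum between any two. Some of them are solitons, for which the vacua on the two sides differ. The statement that every state ends in this way is *asymptotic completeness* (AC).

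Fröhlich, Griesemer and Schlein [FGS02], following Dereziński and Gérard [DG99], proved AC for an atom coupled to a Bose field with a mass or an infrared cutoff. There the escaping bosons are free, the interaction has a fixed centre, and the field has one vacuum. Here we give up all three simplifications. Consider

$$H=\int dx\,:\!\tfrac12\pi^2+\tfrac12(\partial_x\phi)^2+\frac{(\phi^2-\xi^2)^2}{8\xi^2}\!:\tag{1}$$

without cutoffs, Wick ordered with respect to mass 1. For large $\xi$ this model has two massive vacua $\omega_\pm$ [GJS76]. Finite-energy sectors $\mathcal H_{ab}$ are labelled by the vacua $a,b=\pm$ at left and right infinity. Our main result is that $\mathcal H_{ab}$ is spanned by scattering states of particles whose vacuum labels form a chain from $a$ to $b$. Already in the vacuum sector, states of mesons alone are not complete.

By a particle we mean an eigenvector of the mass operator, as bound states are eigenvectors of the Hamiltonian in [FGS02]. We do not count the species, and we do not exclude masses embedded in the continuum.

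The problem of AC in local field theory goes back to Haag and Swieca [HS65]. It was solved for spatially cut-off $P(\phi)_2$ Hamiltonians [DG00], for integrable models [Le08], and in the two- and three-particle regions of weakly coupled $P(\phi)_2$ models [SZ76, CD82]. General partial results are in [DyG14, Kr23]; the first of these papers leaves theories with solitons for future work. Soliton sectors were constructed in [Fr76, Sch96], and their mass gap was estimated in [BFG78]. To our knowledge it was not known that the kink sector of (1) contains a mass shell.

The proof has three main ingredients.

The first replaces the Fock space map $\breve\Gamma(j)$ of [DG99]. We take two copies of the theory and exchange their right halves. This exchange is familiar from [Sch96, Mü98]. After high frequencies are filtered out, it cuts a state in two wherever the state looks like one of the vacua. It also yields a stress-energy tensor, by a variant of the Noether construction of [BDL86].

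The second is a convex function in the spirit of Graf [Gr90]. Think of a state as finitely many lumps, with energies $E_j\ge m$ and centres $x_j(t)$, and put

$$\Theta(t,x)=\sum_jE_j\,(x_j(t)-x)_+ .$$

By Lorentz invariance $\Theta$ is affine away from the lumps, and it has a convex corner in $x$ at each lump. The maximum of $\Theta(t,y)-(y-x)^2/2R$ over $y$ is therefore attained away from the lumps, and so it is convex in $t$. The operator version of this remark says that time-averaged pressure is almost non-negative. From there we follow the plan of [GS97, FGS02], with an asymptotic observable, a Deift–Simon operator and a Mourre-type induction in the energy.

The third shows that (1) has no third vacuum. Sum rules place every vacuum locally near a free one. Exchanging a long interval with $\omega_+$ or $\omega_-$ then costs less energy than the mass gap, which forces the two states to agree.

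Sect. 2 states the assumptions and results. Sects. 3 and 4 construct the cut and the stress-energy tensor. Sect. 5 contains the propagation estimate, Sect. 6 the asymptotic observable, and Sect. 7 the Deift–Simon operator. AC is proved in Sect. 8, and Sect. 9 treats the model (1). Technical lemmas are deferred to three appendices.

## 2 Definition of the System and Basic Assumptions

Let $\mathcal H$ be separable, and let $U(t,x)=e^{itH-ixP}$ with $H\ge|P|$. Write $X(z)=U(z)XU(z)^*$ and $X(x)=X(0,x)$. Let $\Pi_E=\chi(H\le E)$, $\mathcal H_E=\operatorname{Ran}\Pi_E$ and $\|X\|_E=\|X\Pi_E\|$.

Let $\mathfrak M$ be a von Neumann algebra with $\mathfrak M(z)\subset\mathfrak M$ for $z$ in the wedge $W=\{x\ge|t|\}$. It contains the operators localized in $W$, including those that change the vacuum at right infinity. Its commutant $\mathfrak M'$ plays the same role on the left.

**(H0)** *Vacua.* $\mathcal V=\ker H$ has a finite orthonormal basis $(\Omega_a)$, and $\Omega=\sum_a\Omega_a$ is cyclic and separating for $\mathfrak M$. There are translation invariant projections $L_a\in\mathfrak M'$ and $R_a\in\mathfrak M$ with $\sum L_a=\sum R_a=1$ and $L_a\Omega=R_a\Omega=\Omega_a$.

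**(H1)** *Mass gap.* $M=(H^2-P^2)^{1/2}\ge m>0$ on $\mathcal V^\perp$.

**(H2)** *Split property.* There are a type I factor $\mathfrak N$ and $\ell_0>0$ with $\mathfrak M(\ell_0)\subset\mathfrak N\subset\mathfrak M$.

**(H3)** *No further vacua.* For all $E,r$ and all $A\in\mathfrak M(-r)\cap\mathfrak M(r)'$,

$$\limsup_{L\to\infty}\Big\|\Pi_E\,\frac1L\int_0^LA(x)\,dx\;\Pi_E\Big\|\le\max_a|\langle\Omega_a,A\Omega_a\rangle| .$$

*Remarks.* (i) Let $e^{-2\pi K}$ be the modular operator of $(\mathfrak M,\Omega)$. By Borchers' theorem [Bo92], $K$ generates Lorentz boosts, with $i[H,K]=P$ and $i[P,K]=H$. The invariant elements of $\mathfrak M$ are spanned by the $R_a$, so boosts fix each $\Omega_a$.

(ii) Hypotheses (H0)–(H2) pass to $\mathcal H\otimes\mathcal H$. On tensor powers, $H,P,K$ denote the total generators and $X_j$ acts on the $j$-th factor.

Put $\mathcal H_{ab}=L_aR_b\mathcal H$. Let $\mathcal H^p_{ab}$ be the closed span of the eigenvectors of $M$ in $\mathcal H_{ab}\cap\mathcal V^\perp$. With $v=P/H$ the velocity, the space of asymptotic states is

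$$\mathcal F=\mathcal V\oplus\bigoplus_{n\ge1}\ \bigoplus_{a_0,\dots,a_n}\chi(v_1<\dots<v_n)\ \mathcal H^p_{a_0a_1}\otimes\dots\otimes\mathcal H^p_{a_{n-1}a_n}.$$

A *creation family with edge $\alpha$* for $\psi\in\mathcal H_{ab}$ is a bounded family $A(t)\in\mathfrak M(t,\alpha t)$ with $A(t)\Omega_a\to\psi$ as $t\to\infty$. The limit below is a velocity-ordered form of the Haag–Ruelle construction; compare [Du18].

**Theorem 1 (Asymptotic Completeness).** *Assume (H0)–(H3). Let $\alpha_1<\dots<\alpha_{n+1}$, and let $\psi_j\in\mathcal H^p_{a_{j-1}a_j}$ have velocity spectrum in a compact subset of $(\alpha_j,\alpha_{j+1})$. Then $\psi_j$ has creation families $A_j(t)$ with edge $\alpha_j$. The limit*

$$\mathsf W_+(\psi_1\otimes\dots\otimes\psi_n)=\lim_{t\to\infty}A_n(t)\cdots A_1(t)\,\Omega_{a_0}$$

*exists and does not depend on their choice. Together with the identity on $\mathcal V$, it extends to a unitary operator $\mathsf W_+:\mathcal F\to\mathcal H$ that intertwines the translations.*

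The same proof applies for $t\to-\infty$, with the order of the velocities reversed. Hence the scattering matrix is unitary.

**Theorem 2.** *For large $\xi$ there is a system satisfying (H0)–(H3) in which $\mathcal H_{++}$ and $\mathcal H_{--}$ are the vacuum Hilbert spaces of the model (1), and $\mathcal H_{+-}$, $\mathcal H_{-+}$ are its kink and antikink sectors. Hence the model is asymptotically complete, and $\mathcal H^p_{+-}\ne\{0\}$.*

## 3 Cutting the Line

### 3.1 Almost Local Operators

Call $X$ *tame* if $X$ and $X^*$ are bounded on every $\mathcal H_E$ and raise the energy by at most a constant. We say that $X$ satisfies the *right condition* if, for all $E$ and $n$,

$$\|\Pi_E[X\otimes1,A]\Pi_E\|\le C_{E,n}\,r^{-n}\|A\|,\qquad A\in\mathfrak M(r)\otimes\mathbf B(\ell^2),\quad r\ge1 .$$

The *left condition* is the same with $\mathfrak M(-r)'$. The tame operators satisfying both form a $*$-algebra $\mathcal A$, with the $C_{E,n}$ and $\|X\|_E$ as seminorms. Let $\mathcal A_0$ consist of those $X\in\mathcal A$ with $X\mathcal V=X^*\mathcal V=0$.

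On $\mathcal H\otimes\mathcal H$, let $\mathsf F$ be the flip. Let $\mathcal T$ consist of the tame $X$ such that $X$ satisfies the left condition and $\mathsf FX$ the right one. Then $\mathcal A\mathcal T\cup\mathcal T\mathcal A\subset\mathcal T$ and $\mathcal T\mathcal T\subset\mathcal A$.

A family of operators is *negligible* if each norm $\|\cdot\|_E$ decreases faster than any power of the parameter. If its other seminorms are polynomially bounded, they then decrease rapidly as well, by interpolation.

### 3.2 The Cut

Write $\mathcal H=\mathcal H^L\otimes\mathcal H^R$ with $\mathfrak N=1\otimes\mathbf B(\mathcal H^R)$. Let $\sigma$ be the unitary on $\mathcal H\otimes\mathcal H$ that exchanges the two factors $\mathcal H^R$. It is localized in a right wedge, and $\mathsf F\sigma$ in a left wedge. It maps $\mathcal H_{ab}\otimes\mathcal H_{a'b'}$ onto $\mathcal H_{ab'}\otimes\mathcal H_{a'b}$. The number

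$$\gamma_a=\langle\Omega_a\otimes\Omega_a,\sigma\,\Omega_a\otimes\Omega_a\rangle$$

is the trace of the square of a density matrix, so it is positive.

Fix a real Schwartz function $w$ on $\mathbb R^2$ with $\int w=1$ and with $\hat w$ supported in the ball of radius $\delta=m/20$. Put $X^\sharp=\int w(z)X(z)\,dz$. Average $\sigma$ over boosts with a smooth, compactly supported probability density, and apply $\sharp$. The result $\tilde\sigma\in\mathcal T$ is self-adjoint and norm smooth under the Poincaré group. By (H1),

$$\tilde\sigma(\Omega_a\otimes\Omega_b)=\delta_{ab}\gamma_a\,\Omega_a\otimes\Omega_a.$$

The *cut* $J:\mathcal H\to\mathcal H\otimes\mathcal H$ is

$$J\psi=\tilde\sigma(\psi\otimes\Xi),\qquad\Xi=\sum_a\gamma_a^{-1}\Omega_a .$$

Its range lies in $\bigoplus_cR_c\mathcal H\otimes L_c\mathcal H$. It satisfies $J\Omega_a=\Omega_a\otimes\Omega_a$, and $d:=1-J^*J$ belongs to $\mathcal A_0$. Up to $O(r^{-\infty})\|A\|$,

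$$JA=A_1J\quad(A\in\mathfrak M(-r)'),\qquad JA=A_2J\quad(A\in\mathfrak M(r)),\tag{2}$$

also for matrix-valued $A$. Likewise, let $X\in\mathcal A$, and put $j=1$ for $u<0$ and $j=2$ for $u>0$. Then $JX(u)-X_j(u)J$ is negligible in $u$. If $X\mathcal V=0$, so is $X_{3-j}(u)J$.

For $I=[y,y']$ we cut twice:

$$J_I=(1\otimes J(y'))J(y),\qquad Q_I=J_I^*(\Pi_0)_2J_I,\qquad B_I=(1-\Pi_0)_2J_I,\qquad G_I=1-Q_I .$$

An index $r$ stands for $I=[-r,r]$. The operator $Q_I$ tests for a vacuum in $I$. It is the identity on $\mathcal V$, and it is localized in $I$ up to tails that decrease rapidly in norm. Moreover,

$$G_I=B_I^*B_I+d(y)+J(y)^*d(y')_2J(y).\tag{3}$$

If $X\in\mathcal A$ and $X\mathcal V=0$, moving $X$ into the middle factor shows that $XQ_r$ is negligible in $r$. The same holds for any $Y$ with $Y^*Y\in\mathcal A$ and $Y\mathcal V=0$. With $Q_0:=1$, define

$$|Y|=\sup_{r\in\{0\}\cup[1,\infty)}(1+r)^4\|YQ_r\|_{E+m}.$$

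We use the following remark repeatedly. Suppose $Y_u$ annihilates $\mathcal V$ and is built from operators located within distance $|u|$ of the origin. Then $\|Y_uQ_r\|_E=O(r^{-\infty})$ for $r\ge4|u|$. So if $Y_u$ is negligible, then $|Y_u|=O(|u|^{-\infty})$.

### 3.3 The Counting Estimate

**Lemma 3.** *For each $E$ and each $\psi\in\mathcal H_E$ there is a function $n_\psi$ with $\int n_\psi^2\le C_E\|\psi\|^2$ such that*

$$\|Y(x)\psi\|\le|Y|\,n_\psi(x),\qquad|\langle\varphi,X(x)\psi\rangle|\le C(|X|+|X^*|)\,n_\varphi(x)n_\psi(x).$$

*Moreover $\int(\|B_r(x)\psi\|^2+\|G_r(x)\psi\|^2)\,dx\le C_E\,r\|\psi\|^2$ for $r\ge1$. All of this also holds on $\mathcal H\otimes\mathcal H$.*

*Proof.* Let $r$ run through $r_02^k$, $k\ge0$, and put $Z_r=G_rQ_{2r}$. Then $|Z_r|=O(r^{-\infty})$. Since $Q_r-Q_{2r}=Q_rG_{2r}-Z_r$,

$$Y=YG_{r_0}+\sum_r(YQ_rG_{2r}-YZ_r).$$

Expanding in this way on one side, or on both, gives the pointwise bounds with

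$$n_\psi(x)=\|G_{r_0}(x)\psi\|+\sum_r\big(r^{-2}\|G_{2r}(x)\psi\|+\|Z_r(x)\psi\|\big).$$

Fix $\Lambda<\infty$. Let $N(Y)$ and $N_*$ be the suprema, over unit vectors $\psi\in\mathcal H_E$, of the $L^2(0,\Lambda)$ norms of $\|Y(x)\psi\|$ and of $n_\psi$. They are finite, and $N$ is translation invariant. All constants below are independent of $\Lambda$.

*Step 1.* We adapt an argument of Buchholz [Bu90]. Write $B=B_r$ and $\nu_E=N(B)^2$. As an operator on its first factor, $B(y)^*$ is localized to the right of $y-r$. By (2),

$$B(x)B(y)^*=(1\otimes1\otimes B(y)^*)(B(x)\otimes1\otimes1)+O(\langle y-x-2r\rangle^{-\infty}),\qquad y>x+2r .$$

Insert this in $\|\int B(y)^*B(y)\psi\,dy\|^2$ and use the Schwarz inequality. The outer factors of $B\psi$ have energy at most $E-m/2$. Hence $\nu_E^2\le(2\nu_{E-m/2}+Cr)\nu_E$. By induction, $\nu_E\le C_Er$.

*Step 2.* In (3) we may move $d(y')$ through $J(y)$ with a negligible error. Thus

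$$N(G_r)\le C_E\sqrt r+CN(d)+O(r^{-\infty})N_*.\tag{4}$$

Also $N(Z_r)\le|Z_r|N_*$. For large $r_0$ it follows that $N_*\le C_E+CN(d)$.

*Step 3.* Let $Y=(\frac1{2L}\int_{-L}^Ld(x)^2dx)^{1/2}$. Then $N(d)^2\le N(Y)^2+CL$. By (H3), $\|Y\|_{E+m}\to0$ as $L\to\infty$. Write $Y=YG_{2L}+YQ_{2L}$, where $|YQ_{2L}|=O(L^{-\infty})$. With (4) and Step 2 we obtain

$$N(d)\le C_{E,L}+o(1)N(d).$$

Fix $L$ large. Then $N(d)$, $N_*$ and $r^{-1/2}N(G_r)$ are bounded, and we let $\Lambda\to\infty$.

On $\mathcal H\otimes\mathcal H$ the square of the corresponding operator $d$ is at most $C(d_1^2+d_2^2)$, so the same proof applies. $\square$

For $X\in\mathcal A_0$ and bounded $\chi$, the operator $X(\chi)=\int\chi(x)X(x)\,dx$ is therefore tame, with $\|X(\chi)\|_E\le C\|\chi\|_\infty$. If in addition $X$ is spread over $[-\ell/2,\ell/2]$, then $X-G_\ell XG_\ell=XQ_\ell+Q_\ell XG_\ell$ is negligible. Hence

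$$|\langle\psi,(X-G_\ell XG_\ell)(x)\psi\rangle|\le O(\ell^{-\infty})\,n_\psi(x)^2.\tag{5}$$

**Lemma 4.** *Let $X\in\mathcal A_0$, $|\chi|\le1$ and $\psi\in\mathcal H_E$. Let $I_1,I_2,I_3$ be the three parts into which $I=[y,y']$ divides the line, with $y'-y\ge1$. The norms of*

$$\Big(J_IX(\chi)-\sum_jX_j(\chi1_{I_j})J_I\Big)\psi,\qquad X_j(\chi1_{I_j^c})J_I\psi,\qquad(1-J_I^*J_I)\psi$$

*are at most $C(n_\psi(y)+n_\psi(y'))$. The analogous statement holds for one cut.*

*Proof.* For one cut, the errors are integrals over $u$ of the negligible operators listed after (2). They annihilate $\mathcal V$, so Lemma 3 applies.

For two cuts we also need that $|Y_2J(-\ell)|$ is bounded by seminorms of $Y$, uniformly in $\ell\ge1$, when $Y\mathcal V=0$. For $r>2\ell$ the remark on $Y_uQ_r$ applies. For $r\le2\ell$, insert $Q_{\min(r,\ell)/2}$ in front of $Q_r$ and move it through $J(-\ell)$ by (2). $\square$

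## 4 Local Energy

### 4.1 The Stress-Energy Tensor

Write $\partial_tX=i[H,X]$ and $\partial_xX=-i[P,X]$. These derivatives preserve $\mathcal A$ and $\mathcal T$. By Lemma 19, commutators with $H_j,P_j,K_j$ act continuously on the algebra $\mathcal A$ of $\mathcal H\otimes\mathcal H$.

**Proposition 5.** *There are symmetric $e,p,s\in\mathcal A_0$ with*

$$\partial_te+\partial_xp=0,\qquad\partial_tp+\partial_xs=0,\qquad e(1)=H,\qquad p(1)=P .$$

Here the argument $1$ is the constant test function.

*Proof.* We work on $\mathcal H\otimes\mathcal H$. Smear $\sigma$ with a real function whose Fourier transform has compact support and equals 1 on a large ball. We obtain $\hat\sigma\in\mathcal T$ that annihilates no vector $\Omega_a\otimes\Omega_b$. These vectors are eigenvectors of $T=(\hat\sigma^2)^\sharp$ with positive eigenvalues. So $D=1-f(T)T\in\mathcal A_0$ for a suitable polynomial $f$.

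Let $D_k$ be the average of $D(x)$ over $[0,2^k]$, smeared in time with bandwidth $k^{-2}$. By Lemma 3, $\|D_k\|_E\le C_E2^{-k}$. The products $D_1\cdots D_k$ have a common bound on their energy transfer, so they are negligible in the parameter $2^k$. Expanding $1=\sum_kD_1\cdots D_{k-1}(1-D_k)$ gives

$$1=\int\tau_z\sigma_z\,dz,\qquad\sigma_z=\hat\sigma(z),\quad\tau_z=F_z\sigma_z,$$

with a negligible family $F_z\in\mathcal A$.

Put $\Lambda(X)=\int\tau_zX\sigma_z\,dz$. For $\partial=\partial_t,\partial_x$ we have $\partial\Lambda(X)=\Lambda(\partial X)+c(X)$, where

$$c(X)=\iint\tau_{z'}\big([\sigma_{z'}\partial\tau_z,X]\,\sigma_z+[\sigma_{z'}\tau_z,X]\,\partial\sigma_z\big)\,dz\,dz'.$$

To see this, insert $1=\int\tau_{z'}\sigma_{z'}\,dz'$ on the left and use $\partial1=0$. The first entries of both commutators lie in $\mathcal A$. Hence $c(H_2),c(P_2),c(K_2)\in\mathcal A$. Define

$$\mathcal E=\Lambda(H_2)-c_x(K_2),\qquad\mathcal P=\Lambda(P_2)+c_t(K_2).$$

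These are the derivatives at $\varsigma=0$ of $i\partial_x\Lambda(e^{i\varsigma K_2})$ and of $-i\partial_t\Lambda(e^{i\varsigma K_2})$. So $\partial_t\mathcal E+\partial_x\mathcal P=0$, and their vacuum expectations vanish. Their space-time derivatives lie in $\mathcal A$.

Both operators satisfy the left condition. The operators $\mathcal E-H_1$ and $\mathcal P-P_1$ satisfy the right one, because

$$\Lambda(H_2)-H_1=\int\tau_z\mathsf F\,[H_1,\mathsf F\sigma_z]\,dz,$$

and similarly for $P$.

Now take the expectation in one fixed vacuum in the second factor, take real parts, and apply $\sharp$. The resulting operators $\mathcal E,\mathcal P$ on $\mathcal H$ annihilate $\mathcal V$. Set

$$e=-\partial_x\mathcal E,\qquad p=-\partial_x\mathcal P=\partial_t\mathcal E,\qquad s=\partial_t\mathcal P .$$

The conservation laws follow. Testing on the dense sets $\mathfrak M'\Omega$ and $\mathfrak M\Omega$ shows that, weakly, $\mathcal E(x)\to0$ as $x\to+\infty$ and $\mathcal E(x)\to H$ as $x\to-\infty$. So $e(1)=H$, and in the same way $p(1)=P$. $\square$

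### 4.2 Macroscopic Observables

Fix an energy $E_0$. Let $u\in C_0^\infty(\mathbb R;[0,1])$ equal 1 on $[0,E_0+c]$, where $c$ exceeds the energy transfers that occur. Through Sect. 7 we replace $e$ by $u(H)\,e\,u(H)$, and likewise $p$ and $s$. This preserves the conservation laws and changes nothing on $\mathcal H_{E_0}$.

Put $X_R(\chi)=\int\chi(x/R)X(x)\,dx$. Write $A\approx B$ if $\|A-B\|_E=O(R^{-\varepsilon})$ for some $\varepsilon>0$ and all $E<E_0$.

**Lemma 6.**

*(i) For smooth test functions that are constant near $\pm\infty$, the operators $e_R(\chi)$ and $p_R(\eta)$ commute with each other, with $H$ and with $P$, up to $O(1/R)$.*

*(ii) If $0\le\chi\in C_0^\infty$, then $e_R(\chi)\ge-CR^{-1/4}$.*

*(iii) Suppose in addition that $\chi\ge1$ on an open interval $\Delta$. Let $g\in C_0^\infty(-\infty,m)$, and let $I\subset\Delta$ be a compact interval. Suppose $\|Y_R\|_E$ is bounded for each $E$, and $Y_RQ_{RI'}\approx0$ uniformly for $I\subset I'\subset\Delta$. Then $Y_R\,g(e_R(\chi))\approx0$.*

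Part (iii) says that a region with less energy than $m$ is in a vacuum. It applies to integrals of operators that annihilate $\mathcal V$ and are located well inside $RI$. The lemma also holds on $\mathcal H\otimes\mathcal H$, with $e_1+e_2$ in place of $e$.

*Proof.* (i) We may ignore the cutoffs, since the conservation laws give $[H,X_R(\chi)]=O(1/R)$ for $X=e,p$, and similarly for $P$.

For $X,X'\in\mathcal A$, the commutator $Z=[X(b),X']$ is negligible in $b$. Indeed, $J(y)Z$ is negligible for $y$ between $b/3$ and $2b/3$. So, up to a negligible error, $Z=\bar dZ$, where $\bar d=O(1/|b|)$ is the average of $d(y)$ over that range. Iterate this identity.

By Lemma 3,

$$[X_R(\chi),X'_R(\eta)]=[X(1),X']_R(\chi\eta)+O(1/R).$$

For $X,X'\in\{e,p\}$, the operator $[X(1),X']$ is a spatial derivative. Integrate by parts.

(ii) For $I=[y,y+\ell]$, Lemma 4 gives

$$\langle\psi,e(1_I)\psi\rangle=\langle J_I\psi,H_2J_I\psi\rangle+O(n_\psi(y)+n_\psi(y+\ell))\|\psi\|.$$

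Integrate against $\chi(y/R)\,dy/\ell$. This gives $e_R(\chi)\ge-C(\ell/R+\sqrt R/\ell)$. Take $\ell=R^{3/4}$.

(iii) Let $I'$ run through small translates of a slight enlargement of $I$. Regard $B=(B_{RI'})$ as a map into $L^2$ of the normalized translation parameter. Choose $0\le\chi_1\in C_0^\infty$ equal to $\chi-1$ on all $I'$. By Lemma 4, $Be_R(\chi)\approx\hat eB$, where

$$\hat e=u(H)\big[e_R(\chi)_1+H_2+e_R(\chi_1)_2+e_R(\chi)_3\big]u(H)+m(1-u(H)^2).$$

The densities inside the bracket are taken without cutoff. Where the middle factor is orthogonal to $\mathcal V$, part (ii) gives $\hat e\ge m-o(1)$. Hence $Bg(e_R(\chi))\approx g(\hat e)B=0$ for large $R$.

Now average the identity

$$Y_R=Y_R\big(Q_{RI'}+B_{RI'}^*B_{RI'}+1-J_{RI'}^*J_{RI'}\big)$$

over $I'$, and use Lemma 4 for the last two terms. $\square$

## 5 The Propagation Estimate

The pressure in the frame moving with velocity $v$ is $s_v=s-2vp+v^2e$.

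**Proposition 7.** *For each $E$ and $v_0$ there are $C,\varepsilon>0$ with the following property. If $0\le f\le1$ and $|v|\le v_0$ are functions on $\mathbb R$ with Lipschitz constant $1/L$, then on $\mathcal H_E$*

$$\frac1\tau\int_0^\tau\!dt\int f(x)\,s_{v(x)}(t,x)\,dx\ \ge\ -C(\tau^{-\varepsilon}+\tau/L).$$

*Proof.* First let $v$ be a number, and put $\mathsf D=iR[H-vP,\cdot\,]$ and $q=p-ve$. Then

$$\mathsf De_R(\chi)=q_R(\chi'),\qquad\mathsf Dq_R(\chi)=(s_v)_R(\chi').$$

Let $h=m/20$. Let $\kappa\ge0$ be smooth, with integral 1 and support in $[-h/8,h/8]$. Put $\kappa_j=\kappa(\cdot-jh)$, and let $\theta_j$ solve $\theta_j''=\kappa_j-\kappa_0$ with $\theta_j(-\infty)=0$. For $|j|\le N$ define

$$Y_j=e_R(\theta_j)-(jh)^2/2,\qquad V_j=\mathsf DY_j .$$

Then $Y_0=0$ and $\mathsf DV_j=(s_v)_R(\kappa_j-\kappa_0)$. Since $|\theta_j|\le|j|h$, we can fix $N$ so that $Y_{\pm N}\le-2h^2$.

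Let $\Phi(y)$ be the convolution of $\max_jy_j$ with a smooth probability density supported in the cube $|y_j|\le h^2/2$. It is convex, and its partial derivatives satisfy $\sum_j\Phi_j=1$. On $\operatorname{supp}\Phi_j$ we have $y_j\ge\max_iy_i-h^2$.

We use the functional calculus of Appendix B. It gives $\Phi_{\pm N}(Y)\approx0$. For $|j|<N$,

$$Y_{j+1}+Y_{j-1}-2Y_j=\tfrac h2\,e_R(\chi_j)-h^2,$$

where $\chi_j\ge0$ is a smoothed tent function with $\chi_j\ge1$ near $\operatorname{supp}\kappa_j$. On $\operatorname{supp}\Phi_j$ the left side is at most $2h^2$, so $e_R(\chi_j)\le6h<m/2$ there. Lemma 6(iii) yields the key relation

$$(s_v)_R(\kappa_j)\,\Phi_j(Y)\approx0 .$$

Put $\Gamma=\operatorname{Re}\sum_j\Phi_j(Y)V_j$. Then $\mathsf D\Phi(Y)\approx\Gamma$. Moreover, as forms on $\mathcal H_E$,

$$\mathsf D\Gamma+(s_v)_R(\kappa_0)=\sum_{i,j}V_i\Phi_{ij}(Y)V_j+O(R^{-\varepsilon})\ge-CR^{-\varepsilon}.$$

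Average this along the line $t(1,v)$, with a smooth probability density on the time scale $\tau_0=TR$. Integrate by parts twice, using that $\Phi(Y)$ is bounded. The corresponding average $X_v$ of $R^{-1}(s_v)_R(\kappa_0)$ then satisfies

$$X_v\ge-CR^{-1}(T^{-2}+R^{-\varepsilon}),$$

uniformly in $|v|\le v_0$. Apply (5) with $\ell=C\tau_0$, and then the last bound of Lemma 3:

$$\int f(x)X_{v(x)}(x)\,dx\ge-C(T^{-1}+TR^{-\varepsilon}).$$

Choose $T=R^{\varepsilon/2}$. Up to $O(\tau_0/L)$, the left side is a time average of $\int f\,s_v\,dx$ on the scale $\tau_0$. Take $\tau_0=\sqrt\tau$ and average once more over $[0,\tau]$. $\square$

## 6 The Asymptotic Observable

From now on $v=x/t$, $R=t$ and $\mathsf D=t\,d/dt$. For $\chi,f\in C_0^\infty(\mathbb R)$ put

$$y_\chi(t)=\int\chi(v)\,e(t,x)\,dx,\quad V_\chi(t)=\int\chi'(v)(p-ve)(t,x)\,dx,\quad S_f(t)=\int f(v)\,s_v(t,x)\,dx .$$

Let $\Gamma_f(t)=\int(a(v)e+b(v)p)(t,x)\,dx$, where $a'=-vf$, $b'=f$, and $a,b$ vanish at $-\infty$. The conservation laws give

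$$\mathsf Dy_\chi=V_\chi,\qquad\mathsf D\Gamma_f=S_f,\qquad\Gamma_{\chi''}=y_\chi+V_\chi .\tag{6}$$

Put $t_n=n^2$ and $\Delta_n(f)=\Gamma_f(t_{n+1})-\Gamma_f(t_n)=O(1/n)$. By Proposition 7,

$$\Delta_n(f)\ge-Cn^{-1-\varepsilon}\qquad\text{if }f\ge0.\tag{7}$$

**Theorem 8.** *On vectors of bounded energy, $\mathsf e(\chi)=\text{s-}\lim y_\chi(t)$ exists, and $V_\chi(t)\to0$ strongly. The operators $\mathsf e(\chi)$ commute with each other and with $H$ and $P$. In their joint spectral representation, $\mathsf e$ is a positive measure on $[-1,1]$ with finitely many atoms and no other part. It satisfies $\mathsf e(1)=H$ and $\mathsf e(v)=P$.*

*Proof.* By (7), for $f\ge0$ the bounded sequence $\Gamma_f(t_n)$ is increasing up to summable errors, so it converges strongly. By linearity $\Gamma_f(t)$ converges for all $f$. Since $\frac d{dt}(ty_\chi)=\Gamma_{\chi''}$, the operator $y_\chi$ has the same limit, and $V_\chi\to0$. Commutativity and positivity follow from Lemma 6(i) and (ii).

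For $X\in\mathcal A_0$ and $c>1$, the integral of $X(t,x)$ against a bounded function over $|x|>ct$ tends to zero strongly. To see this, test the left part on $\mathfrak M\Omega$ and the right part on $\mathfrak M'\Omega$. This gives the support of $\mathsf e$ and $\mathsf e(1)=H$. Together with $V_\chi\to0$, for $\chi(v)=v$ on $[-2,2]$, it gives $\mathsf e(v)=P$.

By Lemma 6(iii), $\mathsf e$ vanishes on any open interval that has a neighbourhood of mass less than $m/2$. So each point of its support has mass at least $m/2$. $\square$

**Lemma 9.** *Let $A_n$ be a bounded sequence with $[A_n,\Delta_n(f)]=O(n^{-2})$ for all $f$, and with $[A_n,V_\chi(t_n)]=O(1/n)$. Then $\sum A_n\Delta_n(f)$ and $\sum n^{-1}A_nV_\chi(t_n)^2$ converge strongly. The hypotheses hold for smooth functions of $y_\chi(t_n)$.*

*Proof.* We may assume $f\ge0$. Let $T_n=(\Delta_n(f)+Cn^{-1-\varepsilon})^{1/2}$. Then $\sum T_n^2$ is bounded, and $[T_n,A_n]=O(1/n)$ by Appendix B. Hence

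$$A_nT_n^2=T_nA_nT_n+O(n^{-3/2}),$$

and the first series converges by the Schwarz inequality.

Write $y=y_\chi$ and $V=V_\chi$. We have

$$y(t_n)=y(t_{n+1})-V(t_{n+1})\log(t_{n+1}/t_n)+O(n^{-2}).$$

So Lemma 6(i) gives the last assertion. By (6),

$$\mathsf D(y^2+yV+Vy)=2V^2+yS_{\chi''}+S_{\chi''}y .$$

Integrating over the intervals $[t_n,t_{n+1}]$ and using the first part shows that $\sum n^{-1}V(t_n)^2$ is bounded. The second series now converges like the first. $\square$

## 7 Inverting the Wave Operator

Fix a bounded open interval $\Delta$. Let $\mathcal K$ be the subspace on which $\mathsf e(\Delta)=0$. Let $\mathcal K_<$ and $\mathcal K_>$ be the subspaces on which $\mathsf e$ is supported to the left and to the right of $\Delta$. For $\eta\in C_0^\infty(\Delta)$ with $\int\eta=1$, put

$$\tilde\sigma_t=\int\eta(x/t)\,\tilde\sigma(t,x)\,\frac{dx}t,\qquad J_t=\tilde\sigma_t(\,\cdot\otimes\Xi).$$

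**Theorem 10.** *The limit $J_+=\text{s-}\lim J_t$ exists on $\mathcal K$. It is a unitary map onto $\bigoplus_cR_c\mathcal K_<\otimes L_c\mathcal K_>$, and it intertwines $U$ with $U\otimes U$ and $\mathsf e$ with $\mathsf e_1+\mathsf e_2$.*

*Every $\psi_2\in L_c\mathcal K_>$ has creation families with any edge in $\Delta$. For each such family and each $\psi_1\in R_c\mathcal K_<$,*

$$J_+^{-1}(\psi_1\otimes\psi_2)=\lim_{t\to\infty}A(t)\psi_1 .\tag{8}$$

*Proof. Existence.* We work on $\mathcal H\otimes\mathcal H$. Choose $0\le\chi\in C_0^\infty(\Delta)$ with $\chi\ge1$ near $\operatorname{supp}\eta$. Choose $g\in C_0^\infty(-m/2,m/2)$ equal to 1 near 0. With $y=y_\chi$ and $V=V_\chi$, consider

$$Z(t)=\tilde\sigma_t\big(g(y)+g'(y)V\big).$$

After an integration by parts, $\mathsf D\tilde\sigma_t$ is an integral over $t\operatorname{supp}\eta$ of derivatives of $\tilde\sigma$. These annihilate the vacua on both sides. So $\mathsf D\tilde\sigma_t$ is bounded on each $\mathcal H_E$, and by Lemma 6(iii) it contributes $O(t^{-\varepsilon})$ to $\mathsf DZ$. By (6),

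$$\mathsf DZ\approx\tilde\sigma_t\big(g''(y)V^2+g'(y)S_{\chi''}\big).\tag{9}$$

For $X\in\mathcal A_0$, the commutator $[\tilde\sigma,X_1(b)+X_2(b)]$ is negligible in $b$ and annihilates the vacua on both sides. By Lemma 3, $\tilde\sigma_t$ therefore commutes with $y$, $V$ and $S_f(t)$ up to $O(1/t)$, and on bounded energies also with $H$ and $P$. Consequently $\tilde\sigma_{t_n}$ satisfies the hypotheses of Lemma 9.

Integrate (9) over $[t_n,t_{n+1}]$, freezing $\tilde\sigma_t$, $y$ and $V$ at $t_n$. Lemma 9 shows that $Z(t)$ converges strongly on $\mathcal H_E$ for $E<E_0$. On $\mathcal K\otimes\mathcal K$ we have $g(y)\to1$ and $V\to0$. Since $E_0$ is arbitrary, $\tilde\sigma_t$ converges there. So $J_t$ converges on $\mathcal K$, and $J_t^*$ converges on $\mathcal K\otimes\mathcal K$.

*Isometry.* Lemma 6(iii), applied to $1-J_t^*J_t$, shows that $J_+$ is isometric. Applied to the difference of two choices of $J_t$, it shows that $J_+$ is independent of $\eta$. The intertwining relations and the inclusion of the range follow from Lemma 4.

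*Surjectivity.* For $\psi_1\in R_c\mathcal K_<$ we may enlarge $\Delta$ and move $\operatorname{supp}\eta$ to the right of 1. Then $J_t\to(\,\cdot\otimes\Omega_c)$ on $\mathfrak M'\Omega_c$, by (2), and this set is dense in $R_c\mathcal H$. Hence, for the original $\eta$ as well,

$$J_t\psi_1\to\psi_1\otimes\Omega_c,\qquad J_t^*(\psi_1\otimes\Omega_c)\to\psi_1 .$$

Symmetrically, $J_t^*(\Omega_c\otimes\psi_2)\to\psi_2$. So $J_t^*(\,\cdot\otimes\psi_2)$, with its tails removed, is a creation family for $\psi_2$ with any edge to the left of $\operatorname{supp}\eta$.

Now let $A(t)$ be any creation family for $\psi_2$ with edge in $\Delta$, and choose $\eta$ to the left of the edge. By (2),

$$J_t^*(\psi_1\otimes\psi_2)=A(t)J_t^*(\psi_1\otimes\Omega_c)+o(1)=A(t)\psi_1+o(1).$$

So $A(t)\psi_1$ converges, and by intertwining its limit lies in $\mathcal K$. Finally,

$$J_tA(t)\psi_1=A(t)_2J_t\psi_1+o(1)\to\psi_1\otimes\psi_2 .\qquad\square$$

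## 8 Asymptotic Completeness

It remains to identify the subspace $\mathcal H^{(1)}$ on which $\mathsf e$ has exactly one atom. The argument is modelled on the inductive proof of the Mourre estimate [FH82]. We now use the densities without cutoff.

The internal pressure is $\Sigma=s(1)-P^2/H$, defined to be zero on $\mathcal V$. Let $\Sigma_\tau$ be its time average over $[0,\tau]$. It commutes with $P$, and $[H,\Sigma_\tau]=O(1/\tau)$. Note that

$$s_v(1)=\Sigma+(P-vH)^2/H .$$

Hence Proposition 7 and a fine partition of unity in $P/H$ give $\Sigma_\tau\ge-o(1)$ on each $\mathcal H_E$.

Let $\mathcal Z$ be the set of $k\ne0$ for which there are unit vectors $\psi_n$, with energy-momentum spectrum shrinking to $k$, such that $\limsup\langle\psi_n,\Sigma\psi_n\rangle\le0$.

**Lemma 11.** *Let $\varphi_n$ be unit vectors in $\mathcal H_E\otimes\ell^2$, and suppose that $\limsup\langle\varphi_n,\Sigma_{\tau_n}\varphi_n\rangle\le0$ with $\tau_n\to\infty$. Then every weak limit of their spectral measures is supported in $\mathcal Z\cup\{0\}$.*

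*Proof.* Let $k\ne0$ be in the support. Take a smooth partition $f^2+\tilde f^2=1$ with $f(k)=1$ and $f$ supported near $k$. Both $f(H,P)$ and $\tilde f(H,P)$ commute with $\Sigma_{\tau_n}$ in the limit. Since $\Sigma_{\tau_n}\ge-o(1)$, its expectation in $f\varphi_n$ is at most $o(1)$. Along a subsequence, $\|f\varphi_n\|$ is bounded below. So some time translate of some normalized component of $f\varphi_n$ has $\langle\Sigma\rangle\le o(1)$. Now shrink the support of $f$. $\square$

**Proposition 12.** *The mass of each $k\in\mathcal Z$ is a finite sum of eigenvalues of $M$.*

*Proof.* Let $k\in\mathcal Z$ have velocity $v$ and a mass $\mu$ that is not an eigenvalue. We show that $k$ is a sum of two or three elements of $\mathcal Z$ with velocity $v$. The claim then follows by induction in steps of $m$.

Let $\psi_n$ be as in the definition of $\mathcal Z$. Applying (5) to $e(1_{[-\ell/2,\ell/2]})$ gives

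$$\ell\,\langle\psi_n,H\psi_n\rangle\le C\int\|G_\ell(x)\psi_n\|^2dx+C .$$

By (3) and Lemma 4, it follows that $\int\|B_\ell(x)\psi_n\|^2dx\ge c\ell$ for large $\ell$.

The part of $J_\ell\psi$ whose two outer factors are vacua has norm $\|C_\ell\psi\|$, where $C_\ell=(\langle\Omega|\otimes1\otimes\langle\Omega|)J_\ell$. We claim that, for fixed $\ell$,

$$\int\|C_\ell(x)\psi_n\|^2dx\to0.\tag{10}$$

Let $\chi_n(M)$ project onto mass intervals that shrink to $\mu$ and contain the mass spectrum of $\psi_n$. Put $O_n=\chi_n(M)u(H)C_\ell^*$. By Lemma 18, $\|O_n\|\to0$, while $\|KO_n\|$ stays bounded. For an interval $I$, apply the identity $i[f(P),K]=f'(P)H$ with $f'=1_I$. It gives

$$\|O_n^*1_I(P)O_n\|\le\frac2m\,|I|\,\|O_n\|\,\|KO_n\| .$$

Kato's criterion [RS78, Thm. XIII.25] bounds $\int\|O_n^*e^{ixP}\psi\|^2dx$ by $2\pi\|\psi\|^2\sup_I|I|^{-1}\|O_n^*1_I(P)O_n\|$. This proves (10).

Let $\mathsf P$ project onto the vectors in $\mathcal H^{\otimes3}$ whose middle factor and at least one outer factor are orthogonal to $\mathcal V$. Define

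$$\Psi(x)=\ell^{-1/2}\,\mathsf P\,J_\ell(x)\psi_n .$$

For large $\ell$, and then large $n$, its $L^2$ norm is bounded below by a positive constant.

Let $T=\Sigma_\tau+(P-vH)^2/H$, which is the time average of $s_v(1)$. We have $T\ge-C\tau^{-\varepsilon}$ and $\limsup_n\langle\psi_n,T\psi_n\rangle\le0$. Hence $\limsup_n\|T\psi_n\|\le C\tau^{-\varepsilon/2}$. By Lemmas 3 and 4,

$$\|(T_1+T_2+T_3)\Psi\|\le C\|T\psi_n\|+C_\tau\ell^{-1/2}.$$

In the same way, $\Psi$ is an approximate eigenvector of $(H,P)$ with eigenvalue $k$.

Let $\tau\to\infty$, taking first $\ell$ and then $n$ large. The terms $(\Sigma_\tau)_j$ and $(P_j-vH_j)^2/H_j$ are all asymptotically non-negative, so each of their expectations tends to zero. Choose $(k_1,k_2,k_3)$ in the support of a limit of the joint spectral measures. Then $k=k_1+k_2+k_3$, and at least two of the $k_j$ are non-zero. These have velocity $v$, and they lie in $\mathcal Z$ by Lemma 11. $\square$

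*Proof of Theorem 1.* Let $f\in C_0^\infty$ be even and equal to 1 on $[-2,2]$. By Theorem 8 and its proof, $S_f(t)-s(1)(t)\to-\mathsf e(v^2)$ strongly, and $\int_T^{2T}S_f\,dt/t\to0$ strongly. On $\mathcal H^{(1)}$ we have $\mathsf e(v^2)=P^2/H$.

So a unit vector $\psi\in\mathcal H^{(1)}$ of bounded energy has time translates in which $\langle\Sigma_{\sqrt T}\rangle\le o(1)$. By Lemma 11 and Proposition 12, its mass distribution is carried by a countable set. Hence $\mathcal H^{(1)}$ is spanned by eigenvectors of $M$.

Take finitely many ordered intervals with disjoint closures. Consider the subspace on which $\mathsf e$ has one atom in each of them and no other atom. Repeated use of Theorem 10 identifies it unitarily with the direct sum, over chains of vacuum labels, of tensor products of the corresponding parts of $\mathcal H^{(1)}$. By (8), the identification is given by the limit in Theorem 1. By Theorem 8, these subspaces and $\mathcal V$ span $\mathcal H$. Vectors with different configurations of atoms are orthogonal, so the identifications combine into one unitary operator.

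Finally, boost covariance makes each rapidity absolutely continuous. Products of two or more particles therefore have absolutely continuous mass spectrum. So every eigenvector of $M$ in $\mathcal V^\perp$ lies in $\mathcal H^{(1)}$, which gives $\mathcal H^{(1)}=\bigoplus\mathcal H^p_{ab}$. $\square$

As in [FGS02], completeness implies relaxation. Let $\mathsf E_a$ project onto the scattering states in which the vacuum at velocity zero is $a$.

**Corollary 13.** *$M$ has no singular continuous spectrum. For all $\psi\in\mathcal H$ and all local $A$ as in (H3),*

$$\lim_{t\to\infty}\langle\psi,A(t,0)\psi\rangle=\sum_a\|\mathsf E_a\psi\|^2\,\langle\Omega_a,A\Omega_a\rangle .$$

*Proof.* The first claim was shown above. For the second, vectors for which $\mathsf e$ vanishes near 0 are dense. Cut such a vector at a small positive and a small negative velocity. The middle factor is then $\Omega_a$ on $\operatorname{Ran}\mathsf E_a$, and $A(t,0)$ acts on that factor by (2). $\square$

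## 9 The Double Well

### 9.1 Known Results

Let $\mathfrak F(I)$ be the von Neumann algebra generated by the time-zero fields $\phi-\xi$ and $\pi$, smeared in $I$, on the Fock space of mass 1. Let $\omega_0$ be the Fock vacuum, $\mathfrak A=\bigcup_I\mathfrak F(I)$, and $\vartheta$ the automorphism $\phi\mapsto-\phi$. In the shifted field, the interaction is $:\!(\phi-\xi)^3/2\xi+(\phi-\xi)^4/8\xi^2\!:$. So as $\xi\to\infty$ the dynamics with a fixed space cutoff converges strongly to the free one. We use the following facts.

**(F1)** The Poincaré group acts geometrically on $\mathfrak A$ by locally normal automorphisms $\alpha_g$. On $\mathfrak F(I)$, the time translation $\alpha_t$ is implemented by the Hamiltonian with any space cutoff equal to 1 on $I+[-|t|,|t|]$ [GJ70, CJ70].

**(F2)** In Fock space $\mathfrak F$ satisfies Haag duality, and there is a type I factor $\mathfrak N_0$ between the algebras of $(1,\infty)$ and $(-1,\infty)$ [Ar64, BL04]. Hence duality holds in every irreducible locally normal representation, and a locally normal automorphism that is trivial outside an interval is inner [Mü98, Thms. 3.1, 4.3]. The same holds for the tensor square.

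**(F3)** For large $\xi$ there are pure, locally normal, Poincaré invariant states $\omega_+$ and $\omega_-=\omega_+\circ\vartheta$. They satisfy $\omega_+(\phi)=\xi+O(1)$ and have a mass gap $m_0>0$ independent of $\xi$ [GJS76]. We call their representations $\rho_\pm$.

**(F4)** In $\rho_\pm$, the forms $\phi(h)$, $\pi(h)$, $:\!\phi^2\!:(h)$ and $:\!\phi^3\!:(h)$ are bounded by $C_\xi(H+1)$ if $|h|\le1$ is supported in a unit interval. The canonical commutators with $H$ hold as forms [GJ72]. Moreover, for $|h|\le1$ and with $C$ independent of $\xi$,

$$\pm:\!\phi^2-\xi^2\!:(h)\le C\xi\,(H+|\operatorname{supp}h|).\tag{11}$$

This is the uniform bound on the vacuum energy density from [GJS75], combined with the chessboard estimate [FS77].

The factor $\mathfrak N_0$ splits each large local algebra into a tensor product, which we write $\mathfrak A=\mathfrak A_L\otimes\mathfrak A_R$. Let $\sigma_0$ be the exchange operator of $\mathfrak N_0\otimes\mathfrak N_0$, and let $\beta=\operatorname{Ad}\sigma_0$.

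Define $\sigma_0(z)$ using the cut-off dynamics. It does not depend on a sufficiently large cutoff: two choices are self-adjoint unitaries, continuous in $z$, that implement the same automorphism. By duality, the products $\sigma_0(z)\sigma_0(z')$ are local observables. They therefore make sense in every locally normal representation. Put $u_z=\sigma_0\sigma_0(z)$.

### 9.2 Vacua Reached with Finite Energy

Let $\mathcal G_E$ be the weak* closed convex hull of the vector states of energy at most $E$ in $\rho_+$ and $\rho_-$. Let $\mathcal G$ be the set of states in $\bigcup_E\mathcal G_E$ that are invariant under spatial translations.

Suppose an almost local operator $B$ has compact energy-momentum transfer outside the forward cone. Then $\int\|B(x)\psi\|^2dx\le C_E\|\psi\|^2$ on $\mathcal H_E$ [Bu90]. The proof also applies to smeared fields, which are bounded on $\mathcal H_E$. So the states in $\mathcal G$ are translation invariant and satisfy the spectrum condition.

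Let $f_{jk}(x)=e^{ikx}f(x-j)$, $j,k\in\mathbb Z$, be a tight frame with $\hat f\in C_0^\infty(-\frac34,\frac34)$. Let $a_b$ be the annihilation operator of mass 1 formed from $\phi-b$ and $\pi$. Put

$$\mathcal N_b=\sum_{j,k}\langle j\rangle^{-4}\langle k\rangle^{1/2}\,a_b^*(f_{jk})a_b(f_{jk}).$$

The terms with $k\ne0$ do not depend on $b$. A bound on $\mathcal N_\xi$ implies norm compactness on each $\mathfrak F(I)$; see Lemma 20.

**Lemma 14.** *$\mathcal G_E$ is norm compact on each $\mathfrak F(I)$. In particular, its elements are locally normal.*

*Proof.* Let $\mu=(1-\partial_x^2)^{1/2}$, and let $\mathsf j$ be the Wick ordered derivative of the interaction. For large $|k|$ the field equation gives

$$a_\xi(f_{jk})\Pi_E=-\frac1{\sqrt2}\int_0^\infty e^{-tH}\,\mathsf j(\mu^{-1/2}e^{-t\mu}\bar f_{jk})\,e^{tH}\Pi_E\,dt .$$

By (F4), the integrand has norm at most $C(1+t^{-1/2})|k|^{-1/2}e^{-t|k|/2}$. For the remaining $k$, stop the integral at $t=1$ and bound the boundary term by (F4). Thus $\|a_\xi(f_{jk})\|_E\le C_{E,\xi}/\langle k\rangle$, and $\mathcal N_\xi$ is bounded on $\mathcal G_E$. $\square$

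The next estimate is uniform in $E$ and $\xi$. Uniformity in $E$ is essential, because the kink mass grows with $\xi$.

**Lemma 15.** *As $\xi\to\infty$, $\omega_+\to\omega_0$ in norm on each $\mathfrak F(I)$. Let $T_\xi\ge0$ be uniformly bounded and uniformly almost local in norm, with $T_\xi\to T$ strongly. Then, for any choice of $\omega_\xi\in\mathcal G$,*

$$\liminf_{\xi\to\infty}\ \omega_\xi(T_\xi+\vartheta T_\xi)\ge\omega_0(T).$$

*Proof.* A state $\omega\in\mathcal G$ is a limit of mixtures $\omega_n$ of bounded energy, averaged over growing space-time squares. Below, $C$ depends on neither $\omega$ nor $\xi$.

*Step 1: sum rules.* By (11), $\omega_n(:\!\phi^2\!:)=\xi^2+O(\xi)$ for large $n$. The second derivative of the potential is $(3\phi^2-\xi^2)/2\xi^2$, so its expectation is $O(1)$.

Along a subsequence the two-point functions converge. The limit is the Fourier transform of a measure $\nu(d\epsilon,dp)$ on the forward cone. Evaluate $[\phi(h),[H,\phi(h)]]$ and $[\pi(h),[H,\pi(h)]]$. For real $h$, Fatou's lemma gives

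$$2\int\epsilon\,|\hat h|^2d\nu=\|h\|^2,\qquad2\int\epsilon^3|\hat h|^2d\nu\le\|h'\|^2+C\|h\|^2 .$$

Since $\epsilon\ge|p|$, the covariance of $\phi$ at $p\neq0$ is at most $1/2|p|$. By the Schwarz inequality, the covariance of $\pi$ is at most $(p^2+C)^{1/2}/2$. Hence

$$\limsup_n\ \omega_n\big(a_b^*(f_{jk})a_b(f_{jk})\big)\le C/k^2,\qquad k\ne0 .$$

*Step 2: the constant mode.* Fix a smooth $h\ge0$ with $\int h=1$, supported in a unit interval. Fix a real $\chi\in C_0^\infty(-1,1)$ with $\int\chi^2=1$. Put

$$\zeta=\phi(h),\qquad\chi_b=\chi(\zeta-b),\qquad\omega_{n,b}=\omega_n(\chi_b\cdot\chi_b).$$

Each $a_b(f_{j0})$ is a combination of $\zeta-b$, of $\pi$, and of $\phi$ smeared with a function of integral zero. The last has variance $O(\langle j\rangle)$ by Step 1. The commutators of $a_b(f_{jk})$ with $\chi_b$ decrease rapidly in $j$ and $k$. The bounds in the proof of Lemma 14 allow us to pass to the limit under the sum over $j,k$. So

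$$\limsup_n\int\omega_{n,b}(\mathcal N_b)\,db\le C.\tag{12}$$

We have $\int\chi_bH\chi_b\,db=H+C$. Apply this localization at $L$ disjoint translates of $h$, and then use (11) with signs chosen according to the values of $b$. Dividing by $L\to\infty$ gives

$$\limsup_n\int\operatorname{sgn}(b^2-\xi^2)\ \omega_{n,b}\big(:\!\phi^2-\xi^2\!:(h)\big)\,db\le C\xi .$$

Now write $:\!\phi^2\!:(h)=b^2+2b(\zeta-b)+:\!(\phi-b)^2\!:(h)$. The last term is form bounded by $C(\mathcal N_b+1)$, because its pair creation kernel is Hilbert–Schmidt and rapidly decreasing in space. It follows that $\int(|b^2-\xi^2|-2|b|)\,\omega(\chi_b^2)\,db\le C\xi$. Therefore

$$\int\big||b|-\xi\big|\ \omega(\chi_b^2)\,db\le C.\tag{13}$$

*Step 3: the limit.* Pass to a subnet along which $\omega_\xi$ and $\omega_\xi\circ\vartheta$ converge weak* on $\mathfrak A$. Let $\nu_\pm$ be the largest locally normal positive functionals dominated by the two limits.

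By (12) and Lemma 20, the functionals $\int_{|b-\xi|<R}\omega_\xi(\chi_b\cdot\chi_b)\,db$ have locally normal limits. So the singular part of the first limit vanishes on $\int_{|b-\xi|<R}\chi_b^2\,db$. The same holds for the second limit. Letting $R\to\infty$ in (13) gives $\nu_+(1)+\nu_-(1)\ge1$. If $\omega_\xi=\omega_+$, then (F3) and (13) give $\nu_+(1)=1$.

Let $B_\xi\to B$ in the strong* topology, boundedly and inside a local type I factor. If $q$ is a finite rank projection in that factor, then $B_\xi^*qB_\xi\to B^*qB$ in norm. Letting $q\uparrow1$, we get

$$\liminf\omega_\xi(B_\xi^*B_\xi)\ge\nu_+(B^*B).\tag{14}$$

The same holds for $\omega_\xi\circ\vartheta$ and $\nu_-$, and (14) extends to uniformly almost local operators.

Apply (14) to energy-decreasing operators. It shows that $\nu_\pm$ are translation invariant functionals of positive energy for the free dynamics. By Lemma 21 they are multiples of $\omega_0$. The inequality of the lemma is now (14) with $B_\xi=T_\xi^{1/2}$.

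Finally, weak convergence of density matrices to a density matrix implies norm convergence. This gives the first claim. $\square$

### 9.3 Rigidity

Choose $w$ as in Sect. 3, with $\delta=m_0/20$. For a local $A\in\mathfrak A\otimes\mathfrak A$ put

$$\tau=\int w(z)\,\sigma_0(z)\alpha_z(A)\,dz,\qquad T_A=(\mathrm{id}\otimes\omega_+)(\tau^*\tau).$$

The operators $\tau^*\tau$ and $\tau(-L)\tau(L')$ are almost local observables with energy transfer less than $m_0$.

**Lemma 16.** *Let $\omega$ be a locally normal, translation invariant state of positive energy. Let $Z$ be the limit of the spatial averages of $T_A$ in its representation. Then $Z$ is central, and on its support $\omega$ is a multiple of $\omega_+$.*

*Proof.* The limit exists and is central by the mean ergodic theorem and locality. Let $\Omega'$ and $\Omega_+$ be the vacuum vectors of $\omega$ and $\omega_+$, and put $O=\tau(-L)\tau(L')$. The vector $O(\Omega'\otimes\Omega_+)$ has energy less than $m_0$, so its second factor is $\Omega_+$.

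Let $C$ be almost local with $C\Omega_+=0$. As $L,L'\to\infty$ we have $OC_1-C_2O\to0$. So $O(C\Omega'\otimes\Omega_+)\to0$.

The gap also gives $\tau^*\tau(\Omega'\otimes\Omega_+)=T_A\Omega'\otimes\Omega_+$. Hence

$$\|O(C\Omega'\otimes\Omega_+)\|^2=\langle C\Omega',T_A(-L)T_A(L')\,C\Omega'\rangle+o(1).\tag{15}$$

Averaging over $L$ and $L'$ yields $ZC\Omega'=0$. Take $C=B^\sharp-\omega_+(B)$, with $B$ an arbitrary local operator. $\square$

**Proposition 17.** *For large $\xi$, every state in $\mathcal G$ is a mixture of $\omega_+$ and $\omega_-$. Moreover $\rho_a=\rho_a^L\otimes\rho_a^R$, with irreducible representations of $\mathfrak A_L$ and $\mathfrak A_R$.*

*Proof.* Let $T_+$ be $T_A$ for $A=1$, and let $T_-=\vartheta T_+$. As $\xi\to\infty$, $T_+$ converges strongly to its free counterpart. The Fock vacuum expectation of the latter is at least $\langle\sigma_0\rangle^2>0$. By Lemma 15, for large $\xi$,

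$$\omega_+(T_+)>0,\qquad\omega(T_++T_-)>0\quad\text{for all }\omega\in\mathcal G.\tag{16}$$

Let $\omega\in\mathcal G$. By Lemma 16, the spatial averages of $1-(T_++T_-)/\omega_+(T_+)$ converge to the central projection that removes the components $\omega_\pm$ from $\omega$. These averages have bounded energy transfer. So the remainder, if it is not zero, belongs to $\mathcal G$ after normalization. It vanishes on $T_\pm$, which contradicts (16).

Next take $\omega=\omega_+$ and $A=1$. Then $O(\Omega_+\otimes\Omega_+)$ is a multiple of $\Omega_+\otimes\Omega_+$. By (15) with $C=1$, the factor has modulus tending to $\omega_+(T_+)>0$. So for some $z$ the unitaries $u_{z+(0,L)}$ have a non-zero weak limit point in $\rho_+\otimes\rho_+$ as $L\to\infty$. This limit point intertwines $\rho_+\otimes\rho_+$ with $(\rho_+\otimes\rho_+)\circ\beta$. By irreducibility, $\beta$ is implemented by a self-adjoint unitary $\sigma_+$.

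Restricting to the first copy shows that $\rho_+$ is quasi-equivalent to the tensor product of its restrictions to $\mathfrak A_L$ and $\mathfrak A_R$. These restrictions are therefore of type I, and $\rho_+$ factorizes.

By (F2), $\beta$ and $(\vartheta\otimes\vartheta)\beta(\vartheta\otimes\vartheta)$ differ by an inner automorphism. So the same argument applies to $\rho_-$. $\square$

### 9.4 The Soliton Sectors

*Proof of Theorem 2.* Let $\mathcal H_{ab}$ carry the irreducible representation $\rho_{ab}=\rho_a^L\otimes\rho_b^R$. Put

$$\mathcal H=\bigoplus_{a,b}\mathcal H_{ab}=\mathcal H^L\otimes\mathcal H^R,\qquad\mathfrak N=1\otimes\mathbf B(\mathcal H^R).$$

The exchange $\sigma$ implements $\beta$.

*Covariance.* In $\rho_+\otimes\rho_+$, the cocycle $u_g=\sigma_+\alpha_g(\sigma_+)$ is continuous in $g$, and it is local by duality. For translations it equals $u_z$, since both implement the same automorphism and both are inverted by $\beta$.

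If a representation $V$ of the Poincaré group implements $\alpha$ in $\rho_{ab}\otimes\rho_{a'b'}$, then $\sigma u_gV(g)\sigma$ implements it in $\rho_{ab'}\otimes\rho_{a'b}$. Starting from $\rho_a\otimes\rho_b$, we find that $\rho_{ab}\otimes\rho_{ba}$ is covariant. So each factor is projectively covariant.

*Positivity.* For local $A$, let $\mu_A$ be the energy distribution of $\sigma A(\Omega_a\otimes\Omega_b)$. Its characteristic function is $(\omega_a\otimes\omega_b)(A^*u_{(t,0)}\alpha_t(A))$. By clustering, the energy distribution of $u_{(0,L)}A(\Omega_a\otimes\Omega_b)$ converges to $\mu_A*\mu_1$ as $L\to\infty$. It is supported in $[0,\infty)$. So the support of $\mu_A$ is bounded below, independently of $A$.

Thus the energy is bounded below in each sector. This excludes the only non-trivial central extension, $[H,P]=ic$. We obtain true representations of the Poincaré group. They are unique on translations, and by Lorentz invariance they satisfy the spectrum condition. Let $U$ be their direct sum. By uniqueness, $\sigma(z)=\sigma u_z$ on all of $\mathcal H\otimes\mathcal H$.

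*(H1).* Suppose the spectrum of $\rho_{-+}\otimes\rho_{+-}$ came arbitrarily close to zero. Then $\omega_-(T_A)>0$ for some local $A$, contradicting Lemma 16. The two soliton sectors have equal spectra by the symmetry $\vartheta$. So each has a mass gap.

*(H0) and (H2).* For $z\in W+(0,\ell_0)$, with $\ell_0$ large, $u_z$ belongs to $\mathfrak A_R\otimes\mathfrak A_R$. So $\sigma(z)\in\mathfrak N\otimes\mathfrak N$. The slices of $\sigma(z)$ generate $\mathfrak N(z)$, and hence $\mathfrak N(z)\subset\mathfrak N$. Define

$$\mathfrak M=\bigvee_{z\in W}\mathfrak N(z).$$

Then (H2) holds. By the Reeh–Schlieder argument, the closure of $\mathfrak M\Omega$ is translation invariant. It therefore contains $\mathfrak A\,\mathfrak N\,\Omega$, which is total in $\mathcal H$. The same reasoning applies to $\mathfrak M'$. The projections $L_a$ and $R_a$ are those onto the left and right labels.

*(H3).* An operator $A$ as in (H3) lies in a type I factor $\mathfrak N(x)\cap\mathfrak N(y)'$. This factor is generated by the slices of the local observable $\sigma(x)\sigma(y)$. So $A\in\mathfrak A$.

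Let $\psi\in\mathcal H_{ab}$ have energy at most $E$, and let $\hat\sigma$ be as in Proposition 5. The vector $\hat\sigma(L)(\psi\otimes\Omega_a)$ lies in $\mathcal H_{aa}\otimes\mathcal H_{ab}$ and has energy at most $E+c$. As $L\to\infty$, its state on the first factor converges to a positive multiple of the state $\psi$. So all states of energy at most $E$ lie in $\mathcal G_{E+c}$. Limit points of their spatial averages belong to $\mathcal G$, and (H3) follows from Proposition 17.

Finally, $\mathcal H_{+-}\neq\{0\}$, and a chain of labels from $+$ to $-$ contains a step $+-$. By Theorem 1, $\mathcal H^p_{+-}\neq\{0\}$. $\square$

## A Localized Vectors and Boosts

Recall that $C_r=(\langle\Omega|\otimes1\otimes\langle\Omega|)J_r$.

**Lemma 18.** *For $u\in C_0^\infty(\mathbb R)$, the operator $u(H)C_r^*$ is compact, and $\|K^ju(H)C_r^*\|\le C_j\,r^{c_j}$ for $r\ge1$.*

*Proof.* The operator $J^*(\,\cdot\otimes\eta)$ is a slice of $\tilde\sigma$, and $J^*(\eta\otimes\cdot\,)$ is a slice of $\mathsf F\tilde\sigma$. Therefore

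$$C_r^*\eta=A_\eta\Omega=A'_\eta\Omega,$$

with $A_\eta$ and $A'_\eta$ bounded and linear in $\eta$. Up to tails, $A_\eta$ is localized to the right of $-r$ and $A'_\eta$ to the left of $r$. Decompose $\tilde\sigma$ into strictly localized pieces with rapidly decreasing norms. It then suffices to treat $A_\eta\in\mathfrak M(-r)$ and $A'_\eta\in\mathfrak M(r)'$.

Let $\eta_n\to0$ weakly, and put $\varphi_n=C_r^*\eta_n$. For $z$ in an open set far to the right, $A_{\eta_n}(z)$ and $A'_{\eta_n}$ lie in a fixed type I factor and in its commutant, respectively. So

$$\langle\varphi_n,U(z)\varphi_n\rangle=\langle\Omega,A_{\eta_n}'^*A_{\eta_n}(z)\Omega\rangle\to0 .$$

The Fourier transform of any vague limit of the spectral measures of $\varphi_n$ thus vanishes on an open set. By the spectrum condition it vanishes identically. Hence $u(H)\varphi_n\to0$, which proves compactness.

Modular theory gives $\|e^{-\pi K}U(0,r)A_\eta\Omega\|\le\|A_\eta\|\|\Omega\|$. The operator $O=u(H)U(0,-r)$ satisfies $\|\mathrm{ad}_K^nO\|\le C_nr^n$. So its blocks between the spectral intervals $[k,k+1)$ and $[l,l+1)$ of $K$ are $O(r^n\langle k-l\rangle^{-n})$. The Schur test now bounds the $j$-th power of the negative part of $K$ on $u(H)A_\eta\Omega$. For the positive part use $A'_\eta$. $\square$

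**Lemma 19.** *Let $X\in\mathcal A$ act on $\mathcal H\otimes\mathcal H$, and let $\mathsf G$ be one of $H_j,P_j,K_j$. Then $\varsigma\mapsto\Pi_Ee^{i\varsigma\mathsf G}Xe^{-i\varsigma\mathsf G}\Pi_E$ is $C^2$ in norm, and $[\mathsf G,X]\in\mathcal A$. The bounds depend only on the seminorms and the energy transfer of $X$.*

*Proof.* Smoothness is clear for $H_j$ and $P_j$. For boosts we write the proof for one copy. For two copies, replace $J_I$ and $\mathsf L$ below by their tensor squares, which are smooth under each boost separately.

A bar denotes the average over $I=[-3r,3r]+x$ with $|x|\le r$. Put $D=1-\overline{J_I^*J_I}$. By Lemma 4, $\|D\|_E=O(r^{-1/2})$.

Let $\mathsf L=u(H)C_{10r}^*$, with $u=1$ on the relevant energies. In the middle factor, $J_I\psi$ is obtained from vacua by a matrix-valued operator localized to the right of $-5r$. It is also obtained by one localized to the left of $5r$. By (2), $\mathsf L^*_2J_I-J_I$ is therefore negligible. Since $J_IX-X_2J_I$ is negligible as well, the operator

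$$X_r=\sum_{i<n}D^i\ \overline{J_I^*(\mathsf LX\mathsf L^*)_2J_I}$$

satisfies $\|X-X_r\|_E=O(r^{-n/2})$.

By Lemma 18 and the smoothness of $\tilde\sigma$, the first three boost derivatives of $X_r$ have norm at most $C_nr^c$, with $c$ independent of $n$. Sum the differences $X_{2r}-X_r$ over dyadic $r$. For large $n$, interpolation shows that the sum converges in $C^2$.

The conjugates of $X$ satisfy the left and right conditions uniformly for $|\varsigma|\le1$. Interpolating these bounds with the bound on the second derivative gives both conditions for $[\mathsf G,X]$. $\square$

## B Functional Calculus

Let $Y_1,\dots,Y_n$ be uniformly bounded self-adjoint operators with commutators $O(1/R)$. Cut off a smooth function $F$ outside a neighbourhood of the product of their spectra, and define

$$F(Y)=\int\hat F(k)\,e^{ik\cdot Y}dk .$$

By Duhamel's formula the following hold up to $O(1/R)$, with constants controlled by finitely many derivatives of the functions.

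1. $F(Y)G(Y)=(FG)(Y)$.
2. For functions of one linear combination of the $Y_j$, the definition agrees with the spectral theorem.
3. $\mathsf DF(Y)=\sum_jF_j(Y)\,\mathsf DY_j$, provided the $\mathsf DY_j$ are bounded and commute with the $Y_i$ up to $O(1/R)$.

If $F$ is a non-negative matrix function, applying the first rule to $(F+R^{-\varepsilon})^{1/2}$ gives $F(Y)\ge-CR^{-\varepsilon}$ for small $\varepsilon$.

For $T\ge0$, the resolvent formula for the square root gives $\|[T^{1/2},A]\|^2\le C\|A\|\,\|[T,A]\|$.

## C Two Lemmas on Fock Space

The first lemma is a form of the compactness theorem of [GJ70]; see also [Br74].

**Lemma 20.** *A bounded set of locally normal positive functionals on which $\mathcal N_\xi$ is bounded is norm precompact on each $\mathfrak F(I)$.*

*Proof.* Choose smooth functions with $\zeta_1^2+\zeta_2^2=1$, where $\zeta_1\in C_0^\infty$ equals 1 on $I$. Replace the fields by $\zeta_1(\phi-\xi,\pi)+\zeta_2(\phi',\pi')$, where $(\phi',\pi')$ is an independent free field in its vacuum. This does not change a functional on $\mathfrak F(I)$.

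The new annihilation operators contain the old ones through $\frac12(\mu^{1/2}\zeta_1\mu^{-1/2}+\mu^{-1/2}\zeta_1\mu^{1/2})$. This is an operator of order 0, rapidly decreasing in $x$. They contain creation operators through the corresponding differences for $\zeta_1$ and $\zeta_2$. These have order $-1$ and are rapidly decreasing in $x$, so they remain Hilbert–Schmidt after multiplication by $(\mu^{1/2}+\langle x\rangle)^{1/2}$.

Hence $d\Gamma(\mu^{1/2}+\langle x\rangle)$ has bounded expectation in the new functionals. This operator has compact resolvent. $\square$

The second is a version of the uniqueness theorem of [We69].

**Lemma 21.** *For the free field of mass 1, $\omega_0$ is the only locally normal, translation invariant state of positive energy.*

*Proof.* Let $\omega$ be such a state, and symmetrize it under the reflection of the free field. Let $\mathrm w(g)$ be the Weyl operator of compactly supported Cauchy data $g$, and let $g_t$ be the evolved data. The function $F(t)=\omega(\mathrm w(g)^*\mathrm w(g_t))$ is bounded and has non-negative frequencies. So does $1/F_0$, where $F_0$ is the corresponding function for $\omega_0$. The quotient

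$$F/F_0=\omega(\mathrm w(g_t-g))/\omega_0(\mathrm w(g_t-g))$$

is real, and therefore constant. Hence $\omega$ and $\omega_0$ agree on $\mathrm w(\dot g)$ for all $g$.

This covers $\pi(h)$, and the field smeared with $(1-\partial_x^2)h$, for $h\in C_0^\infty$. A general test function is of the latter form up to distant translates of fixed functions with exponentially small coefficients. By translation invariance these terms tend to zero in probability. So all second moments are those of $\omega_0$. The annihilation operators therefore annihilate $\omega$, and $\omega=\omega_0$. $\square$
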